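\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem{corollary}[Theorem]{Corollary}
\newtheorem{proposition}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}
\newtheorem{situation}[Theorem]{Situation}
\newtheorem{remark}[Theorem]{Remark}

\newcommand{\sX}{\mathscr X}
\newcommand{\sY}{\mathscr Y}
\newcommand{\cO}{\mathcal O}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bC}{\mathbf C}
\newcommand{\bP}{\mathbf P}
\newcommand{\rH}{\mathrm H}
\newcommand{\rD}{\mathrm D}
\newcommand{\sHom}{\underline{\mathrm{Hom}}}
\newcommand{\sEnd}{\underline{\mathrm{End}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
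\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[The resolution property and coarse spaces]
{The Resolution Property and Coarse Moduli Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We prove that an algebraic stack with finite inertia has the resolution property if its coarse moduli space does, with no hypothesis on dimension, singularities, tameness or line bundles. More generally, the property ascends along separated quasi-finite morphisms to tame stacks. We then show that the converse is false: there is a smooth proper Deligne--Mumford stack with the resolution property whose coarse space does not have it. In particular, the resolution property fails for a proper algebraic space with finite quotient singularities.
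\end{abstract}
\maketitle

\section{Introduction}

A noetherian algebraic stack has the \emph{resolution property} when each of its coherent sheaves is a quotient of a vector bundle. A stack with finite inertia can lack vector bundles for two reasons. Its coarse moduli space may have too few of them, or the representations of its stabilizers may fail to fit together into a bundle. In this paper we show that the second difficulty never occurs by itself.

\begin{Theorem}\label{T1}
Let $\sX$ be an algebraic stack with finite inertia which is of finite type over a noetherian algebraic space. Assume one of the following.
\begin{enumerate}
\item The coarse moduli space of $\sX$ has the resolution property.
\item There is a separated quasi-finite morphism $\sX\to\sY$, not necessarily representable, to a tame stack $\sY$ of finite type over the same base which has the resolution property.
\end{enumerate}
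Then $\sX$ has the resolution property. In particular, it is a global quotient stack.
\end{Theorem}

The first case is contained in the second. Note that $\sX$ may be wild and non-reduced, and that its coarse space need not be a scheme or carry a nontrivial line bundle.

One might expect the implication to be reversible, at least for smooth stacks in characteristic zero. Their coarse spaces are $\bQ$-factorial, and a separated $\bQ$-factorial scheme has an ample family of line bundles. Our second result shows that this expectation is wrong.

\begin{Theorem}\label{T2}
The following exist over $\bC$.
\begin{enumerate}
\item A smooth proper Deligne--Mumford stack of dimension $6$ with the resolution property, whose coarse space $X$ has a point whose ideal sheaf is not a quotient of any vector bundle.
\item A smooth complete toric variety $M$ such that the algebraic space $\Sym^n M$ does not have the resolution property for any $n\geq 48$.
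\end{enumerate}
\end{Theorem}

Thus the resolution property is not inherited by quotients by finite groups. Moreover, Totaro's question of whether it holds for all separated spaces (see \cite{Totaro}, and \cite{AHL} for a recent account) has a negative answer already for proper algebraic spaces with finite quotient singularities.

Theorem \ref{T1} has several immediate consequences. As usual, $\Br'(\sX)$ is the torsion subgroup of $\rH^2(\sX,\mathbf G_m)$ and $\Br(\sX)$ is the subgroup of classes of Azumaya algebras.

\begin{corollary}\label{C}\hfill
\begin{enumerate}
\item If $\sX$ is as in Theorem \ref{T1}, then $\Br(\sX)=\Br'(\sX)$. In particular, this holds for every tame stack of finite type with the resolution property.
\item Every stack with finite diagonal which is of finite type over a field and of dimension at most $2$ has the resolution property.
\item Let $X$ be a noetherian algebraic space with the resolution property. Then every gerbe over $X$ with finite inertia is a global quotient stack.
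\end{enumerate}
\end{corollary}

To prove Theorem \ref{T1} we extend a vector bundle across one generic point of the boundary at a time. This requires us to change the bundle, over all of its domain, until it has a standard form on a punctured henselian neighborhood of that point. We show that two local operations can be carried out globally. Passing to a kernel can be done up to an arbitrarily small error, using divided powers. Passing to a self-extension can be done exactly, using the exterior algebra of an \'etale neighborhood. The error of the first operation is then absorbed into a bundle which has a self-extension of the standard form.

To prove Theorem \ref{T2} we use the toric threefold defined by Jessen's icosahedron \cite{Jessen}. Its symmetric vector bundles satisfy an inequality for the second Chern character, and those which attain equality are too rigid to generate. A computation with the Atiyah class shows that every bundle coming from the symmetric square attains equality.

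\medskip
\noindent\textbf{Previous results in the literature}: Our starting point is the work of Mathur \cite{Mathur}, who proved the resolution property for separated tame stacks over a field which are either curves or normal surfaces, and for separated algebraic space surfaces. Corollary \ref{C}(2) removes tameness and normality from this result. In higher dimensions, Gabber proved $\Br=\Br'$ for schemes with an ample line bundle (see \cite{dJ}), and Kresch and Vistoli \cite{KV} deduced that smooth, generically tame, separated Deligne--Mumford stacks with quasi-projective coarse space are quotient stacks. For wild versions see \cite{BHM} and \cite[Example 2.8]{GHM}. Recently Gallardo, Hernandez and Mathur \cite[Theorem 1.5]{GHM} treated gerbes banded by finite flat commutative group schemes over a base with an ample line bundle. Corollary \ref{C}(3) answers their Question 2.11 over noetherian bases with the resolution property.

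Several ideas below have earlier sources. The use of regular representations as a local model, and of $K$-theory to patch along flat neighborhoods, comes from \cite[\S\S3.2, 4.1]{Mathur} and goes back to Gabber \cite{Gabber}. Proposition \ref{cores} is a variant of Thomason's theorem on dense subcategories \cite{Thomason}. The plan of ruling out resolutions by forcing equality in an inequality of Bogomolov type is due to Voisin \cite[Appendix]{Voisin}, who applied it to complex tori. Other constraints on the Chern classes of singular varieties appear in \cite{ACK}.

\medskip
\noindent\textbf{The structure of the paper}: The rest of this section recalls standard facts and makes a first reduction. Section two collects the tools: regular bundles on wild and on tame stacks, exterior powers of \'etale algebras, and finite coresolutions over a punctured spectrum. In section three we prove Theorem \ref{T1} and Corollary \ref{C}. Section four contains the proof of Theorem \ref{T2} and is independent of sections two and three.

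\tableofcontents

\subsection{The Resolution Property and Coarse Spaces}

All vector bundles have constant rank, and $E^n$ means $E^{\oplus n}$. We use the following results.

\begin{Theorem}[\cite{Totaro}, {\cite[Theorem 1.1, Proposition 5.3]{Gross}}]\label{TG}
A noetherian stack with affine stabilizers has the resolution property if and only if it is of the form $[W/\GL_n]$ with $W$ quasi-affine. In that case it has affine diagonal. The property passes from the target to the source of a quasi-affine morphism, passes to products with $\mathrm B\GL_r$, and descends along finite flat surjections.
\end{Theorem}

\begin{Theorem}[\cite{KM}, {\cite[\S6]{Rydh}}]\label{KMthm}
Let $\sX$ be a stack with finite inertia, of finite type over a noetherian algebraic space $S$. It has a coarse space $\pi\colon\sX\to X$, of finite type over $S$, and $X$ is separated over $S$ if $\sX$ is. The map $\pi$ is a proper quasi-finite universal homeomorphism whose formation commutes with flat base change. \'Etale locally on $X$, there is a finite flat surjection onto $\sX$ from an affine scheme.
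\end{Theorem}

The stack is \emph{tame} if $\pi_*$ is exact on quasi-coherent sheaves. In this case the coarse space commutes with all base changes \cite[Corollary 3.3]{AOV}.

\subsection{A First Reduction}

We claim that it is enough to prove Theorem \ref{T1} in the following setting.

\begin{situation}\label{sit}
The coarse space map factors as $\pi\colon\sX\to\sY\to X$, where $\sY$ is a tame stack with coarse space $X$ and with the resolution property. The diagonal of $X$ is affine.
\end{situation}

Indeed, let $\sX\to\sY$ be as in Theorem \ref{T1}(2) and let $X\to X_0$ be the induced map of coarse spaces. It is separated and quasi-finite, hence quasi-affine by Zariski's main theorem. So we may replace $\sY$ by $\sY\times_{X_0}X$. To see that $X$ has affine diagonal, let $T_1,T_2\to X$ be affine \'etale charts such that $\sY\times_XT_i$ has a finite cover by an affine scheme $C_i$. Then $C_1\times_{\sY}C_2$ is affine by Theorem \ref{TG}, and it is finite and surjective over $T_1\times_XT_2$. The latter is therefore affine by Chevalley's theorem \cite[Tag 07VP]{stacks}.

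In sections two and three we work in Situation \ref{sit}. Subscripts denote base change over $X$, and we omit pullbacks from $X$ or $\sY$ from the notation. For Theorem \ref{T1}(1) one may take $\sY=X$.

\section{Tools}

\subsection{Regular Vector Bundles on Wild Stacks}

Let $R$ be a noetherian henselian local ring with a morphism $\Spec R\to X$. By Theorem \ref{KMthm} there is a finite flat surjection $q\colon C\to\sX_R$ from a scheme $C$ which is finite over $R$. Put $\chi=q_*\cO_C$ and $d=\rk\chi$. Vector bundles on the semi-local scheme $C$ are free, so the projection formula gives
\begin{equation}\label{absorb}
F\otimes\chi\cong\chi^{\rk F}\qquad\text{for every vector bundle $F$ on $\sX_R$.}
\end{equation}
The endomorphism ring of a vector bundle on $\sX_R$ is a finite $R$-algebra. Hence the Krull--Schmidt theorem holds for such bundles.

\begin{definition}
Let $X'$ be a noetherian algebraic space over $X$. A vector bundle $E$ on $\sX_{X'}$ is \emph{regular} if $E_R^{\,d}\cong\chi^{\rk E}$ for every noetherian henselian local ring $R$ over $X'$, where $\chi$ and $d$ are as above.
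\end{definition}

The choice of $q$ is irrelevant, because a second choice gives $\chi^{d'}\cong\chi\otimes\chi'\cong\chi'^{\,d}$. Regularity is stable under base change, and $\chi$ itself is regular.

\begin{lemma}\label{reg}
Let $E$ and $E'$ be regular bundles on $\sX_{X'}$, and let $R$ be as above.
\begin{enumerate}
\item The bundle $E^\vee$ is regular, and so is $E\otimes F$ for any vector bundle $F$.
\item We have $\mathrm R^i\pi_*E=0$ for $i>0$.
\item If two terms of a short exact sequence of vector bundles are regular, then so is the third, and the sequence splits over $R$.
\item If $\rk E'\leq\rk E$, then $E'_R$ is a direct summand of $E_R$.
\item If $\rk E>0$, then the stabilizers act faithfully on the fibers of $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Dualizing $\chi^\vee\otimes\chi\cong\chi^d$ gives $(\chi^\vee)^d\cong\chi^d$. Together with \eqref{absorb} this proves (1). Part (2) follows from $\rH^i(\sX_R,\chi)=\rH^i(C,\cO_C)=0$. In (3) one of the outer terms is regular, so the sequence splits over $R$ by (1) and (2). The rest of (3), as well as (4), follows from the Krull--Schmidt theorem. Finally, a stabilizer acts freely on the corresponding fiber of $q$ and hence faithfully on the fiber of $\chi$.
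\end{proof}

\subsection{An Absorbing Bundle on a Tame Stack}

When $\sY=X$ the next lemma holds with $\rho=\cO_X$.

\begin{lemma}\label{steinberg}
There is a nonzero vector bundle $\rho$ on $\sY$ such that $F\otimes\rho_R\cong\rho_R^{\,\rk F}$ for every noetherian local ring $R$ over $X$ and every vector bundle $F$ on $\sY_R$.
\end{lemma}

\begin{proof}
By Theorem \ref{TG} there is a vector bundle $V$ on $\sY$ on which all stabilizers act faithfully. We may assume that it has $\cO$ as a summand. Let $r=\rk V$ and let $N$ be a common multiple of the orders of the stabilizers. Let $\rho$ be the bundle associated with $V$ and the induced $\GL_r$-module of highest weight $(N-1)(r-1,\dots,1,0)$. This module is free over $\bZ$, and by Weyl's formula \cite[II.5]{Jantzen} its character is
\[
\prod_{i<j}\frac{x_i^N-x_j^N}{x_i-x_j}.
\]
In characteristic zero, a nontrivial element of a stabilizer has two distinct eigenvalues on $V$, and both are $N$th roots of unity. So its trace on $\rho$ vanishes, and $F\otimes\rho$ and $\rho^{\rk F}$ are isomorphic representations of every geometric stabilizer.

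The same holds in characteristic $p$. Indeed, a geometric stabilizer is then a semidirect product of a diagonalizable group and a constant group of order prime to $p$ \cite[\S2]{AOV}. It lifts to a linearly reductive group scheme over the Witt vectors. Representations lift, faithful ones to faithful ones, and the spaces of homomorphisms between lifts have the same dimension on both fibers. So the isomorphism can be checked in characteristic zero.

By the Noether--Deuring theorem, $F\otimes\rho$ and $\rho^{\rk F}$ are thus isomorphic on the residual gerbe of the closed point of $\sY_R$. Since $\rH^0(\sY_R,-)$ is exact, such an isomorphism lifts to $\sY_R$, where it is an isomorphism by Nakayama's lemma (compare \cite[\S2.1]{Mathur}).
\end{proof}

\subsection{Exterior Powers of \'Etale Algebras}

\begin{lemma}\label{wedge}
Let $X'$ be a noetherian algebraic space with affine diagonal, let $p\colon T\to X'$ be \'etale with $T$ affine, and put $P=p_*\cO_T$. For $k\geq1$ let $T_k\to X'$ be the space of $k$-element subsets of the fibers of $p$. Then $T_k$ is affine, and $\bigwedge^kP$ is the direct image of a line bundle on $T_k$. In particular $\bigwedge^kP=0$ for $k\gg0$.
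\end{lemma}

\begin{proof}
The $k$-fold fiber power of $T$ over $X'$ is affine, and the complement of its diagonals is open and closed. The space $T_k$ is the quotient of this complement by the free action of $S_k$, so it is affine. It is empty for $k\gg0$. The map
\[
a_1\wedge\dots\wedge a_k\longmapsto\bigl((t_1,\dots,t_k)\mapsto\det(a_i(t_j))\bigr)
\]
goes from $\bigwedge^kP$ to the direct image of the line bundle on $T_k$ defined by the sign character. Both sheaves are flat, and the map is bijective on geometric fibers. A map of flat modules over a noetherian ring which is bijective on all fibers is an isomorphism.
\end{proof}

\begin{lemma}\label{lazard}
Let $p\colon T\to X$ be \'etale with $T$ affine. On $\sY$, the sheaf $P=p_*\cO_T$ is a filtered colimit of vector bundles.
\end{lemma}

\begin{proof}
It suffices to show that any map $F\to P$ from a coherent sheaf factors through a vector bundle. Choose a bundle $L$ and a surjection $L^\vee\to F^\vee$. As $P$ is flat, we have
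\[
\Hom(F,P)=\rH^0(\sY,F^\vee\otimes P)=\rH^0(\sY_T,F^\vee),
\]
and similarly for $L$. Since $\sY$ is tame and $T$ is affine, $\Hom(L,P)\to\Hom(F,P)$ is surjective.
\end{proof}

\subsection{Finite Coresolutions over a Punctured Spectrum}\label{ss:punct}

Let $R$ be a noetherian henselian local ring over $X$ whose punctured spectrum $Q$ is nonempty. Let $\mathbf E$ be the exact category of regular bundles on $\sX_Q$. For nonzero $V\in\mathbf E$, let $\mathbf C(V)$ be the class of $H\in\mathbf E$ admitting an exact sequence
\[
0\to H\to V^{a_0}\to\dots\to V^{a_m}\to0.
\]
All cycles of such a sequence are regular by Lemma \ref{reg}(3).

\begin{proposition}\label{cores}
If $H\in\mathbf E$ and $[H]\in\bZ[V]$ in $K_0(\mathbf E)$, then $H\in\mathbf C(V)$.
\end{proposition}

\begin{proof}
Write $\mathbf C=\mathbf C(V)$. Let $x_1,\dots,x_c$ generate the maximal ideal of $R$. The Koszul complex of $x_1^m,\dots,x_c^m$ gives a complex $K_m=[R^c\to\bigwedge^2R^c\to\cdots]$ in degrees $0,\dots,c-1$, with a map $R\to K_m$ which is a quasi-isomorphism over $Q$. The colimit of the $K_m$ is the \v Cech complex of the cover $Q=\bigcup D(x_i)$. By Lemma \ref{reg}(2) this cover computes the cohomology of regular bundles. Hence, for bounded complexes $I,J$ in $\mathbf E$:
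\begin{equation}\label{chain}
\begin{gathered}
\text{each morphism $I\to J$ in the derived category of $\sX_Q$}\\
\text{is represented by a chain map $I\to J\otimes K_m$, for $m\gg0$.}
\end{gathered}
\end{equation}

\emph{Step 1: if two terms of an exact sequence $0\to A\to E\to B\to0$ in $\mathbf E$ lie in $\mathbf C$, then so does the third.} Write $I_A,I_E,I_B$ for coresolutions, when they exist. If $A,B\in\mathbf C$, the cone of a chain map $I_B[-1]\to I_A\otimes K_m$ representing the extension class is a coresolution of $E$. If $E,B\in\mathbf C$, the shifted cone of $I_E\to I_B\otimes K_m$ is a coresolution of $A$.

Now let $A,E\in\mathbf C$. The obstruction to extending $A\to I_A^0$ to $E$ lies in $\Ext^1(B,I_A^0)$. It vanishes over each $D(x_i)$, so it is killed by a power of each $x_i$. After replacing $I_A$ by $I_A\otimes K_m$, the obstruction is therefore zero. Then the pushout of $E$ along $A\to I_A^0$ is $I^0_A\oplus B$, and we obtain an exact sequence
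\[
0\to E\to I_A^0\oplus B\to I_A^0/A\to0.
\]
Its outer terms lie in $\mathbf C$, so $I_A^0\oplus B\in\mathbf C$ by the first case. Hence $B\in\mathbf C$ by the second.

\emph{Step 2: every $H\in\mathbf E$ is a direct summand of an object of $\mathbf C$.} By Lemma \ref{reg}(4) the evaluation map $\pi_*\sHom(V,H)\otimes V\to H$ is surjective. As $Q$ is quasi-affine, $H$ is a quotient of some $V^a$. Iterating, we get a complex $I=[V^{a_c}\to\dots\to V^{a_0}]$ whose only cohomology is $H$ in degree $0$ and a regular bundle $H'$ in degree $-c$. Since $\Ext^{c+1}(H,H')=0$, the map $I\to H$ has a section in the derived category. Represent it by a chain map $H\to J=I\otimes K_m$. Then $H$ is a summand of $\ker(J^0\to J^1)$, which lies in $\mathbf C$. The complementary summand is regular.

\emph{Step 3.} Call $H,H'\in\mathbf E$ equivalent if $H\oplus A\cong H'\oplus A'$ for some $A,A'\in\mathbf C$. By Step 2 the equivalence classes form a group under $\oplus$. The class map is additive on an exact sequence $0\to A\to E\to B\to0$: if $A\oplus A'$ and $B\oplus B'$ lie in $\mathbf C$, then so does $E\oplus A'\oplus B'$. So this map factors through $K_0(\mathbf E)/\bZ[V]$. By Step 1, an object with trivial class lies in $\mathbf C$.
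\end{proof}

\section{The Resolution Property Ascends from the Coarse Space}

We will construct a nonzero regular bundle on $\sX$ by noetherian induction. Let $U\subsetneq X$ be open, let $Z$ be its reduced complement, and let $\eta$ be a generic point of $Z$. Let $R$ be the henselian local ring of $X$ at $\eta$ \cite[Tag 0BGW]{stacks}. Its punctured spectrum is $Q=\Spec R\times_XU$. Fix $\chi$ on $\sX_R$ as in \eqref{absorb}, and $\rho$ as in Lemma \ref{steinberg}.

By a \emph{neighborhood} we mean an \'etale map $p\colon T\to X$ with $T$ affine, together with a point over $\eta$, such that $T_Z\to Z$ is an open immersion. Then $\Spec R$ is the limit of the neighborhoods and $Q$ is the limit of the schemes $T_U$. By Mayer--Vietoris patching \cite[Theorem B]{HR}, coherent sheaves on $\sX_U$ and $\sX_T$ with an isomorphism over $T_U$ glue to a sheaf over the open subspace $U\cup p(T)$. The same holds on $X$.

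\begin{definition}
A regular bundle $H$ on $\sX_Q$ is \emph{global} if, for some $n>0$, the bundle $(H\otimes\rho)^n$ is the restriction of a regular bundle on $\sX_U$.
\end{definition}

Restrictions of regular bundles on $\sX_U$ are global, as are direct sums of global bundles. If $H^n$ is global for some $n>0$, then so is $H$. Moreover, by Lemma \ref{steinberg}, for vector bundles $F_i$ on $\sY_R$:
\begin{equation}\label{coeff}
\textstyle\bigoplus_i H_i\otimes F_i\ \text{ is global if and only if }\ \bigoplus_i H_i^{\,\rk F_i}\ \text{ is global.}
\end{equation}
Our goal is to show that $\chi_Q$ is global. Until the end of the proof of Proposition \ref{chiglobal} we assume that $Q$ is nonempty.

\subsection{Kernels}

Write $\rD^bW=(\Sym^bW^\vee)^\vee$ for the divided powers of a bundle $W$.

\begin{lemma}\label{kernel}
Let $A$ and $B$ be regular bundles on $\sX_U$ with $\rk A\geq\rk B$.
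\begin{enumerate}
\item There is a nonzero bundle $W$ on $\sY$ such that, with $W^+=\cO\oplus W$, there is for every $b\geq1$ an exact sequence of regular bundles on $\sX_U$
\[
0\to N_b\to A\otimes\rD^bW^+\to B\otimes\rD^{b-1}W^+\to0.
\]
\item Given a surjection $\phi\colon A_Q\to B_Q$ with kernel $H$, we can arrange that
\[
(N_b)_Q\cong(H\otimes\rD^{b-1}W^+)\oplus(A_Q\otimes\rD^bW).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal M$ be a coherent sheaf on $X$ extending $\mathcal H=\pi_*\sHom(A,B)$, and choose a surjection $W\to\mathcal M$ on $\sY$ from a nonzero bundle. Extending it by zero to $W^+$, we get a map $g\colon A\otimes W^+\to B$ on $\sX_U$. Consider
\[
g_b\colon A\otimes\rD^bW^+\to A\otimes W^+\otimes\rD^{b-1}W^+\to B\otimes\rD^{b-1}W^+.
\]
We check that $g_b$ is surjective at a geometric point $x$. By Lemma \ref{reg}(4), some element of the fiber of $\mathcal H$ at $\pi(x)$ induces a surjection $A_x\to B_x$. So there is a basis $e_1,e_2,\dots$ of $W^+_x$ such that, writing $\gamma_i=g(-\otimes e_i)$, the map $\gamma_1$ is surjective. In the divided monomial basis,
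\[
g_b(a\otimes e^{[J+\epsilon_1]})=\gamma_1(a)\otimes e^{[J]}+\sum_{i>1}\gamma_i(a)\otimes e^{[J+\epsilon_1-\epsilon_i]}.
\]
The terms in the sum have first exponent $J_1+1$. Descending induction on $J_1$ shows that $g_b$ is surjective, and its kernel $N_b$ is regular by Lemma \ref{reg}. This proves (1).

For (2) we choose $\mathcal M$ with more care. Let $u_1=\mathrm{id},u_2,\dots,u_m\in\End(A_Q)$ generate the sheaf $\pi_*\sEnd(A_Q)$. Since $\phi$ is locally split, the $\phi u_i$ generate $\mathcal H_Q$. Let $M\subset\Hom(A_Q,B_Q)$ be the $R$-module which they span. Spreading $M$ out to a neighborhood, glueing it to $\mathcal H$, and extending to $X$, we obtain $\mathcal M$ with $\mathcal M_R=M$.

The functor $\rH^0(\sY_R,-)$ is exact. So $W_R\to M$ lifts through the surjection $R^m\to M$, and $\phi\in M$ lifts to a section $s$ of $W_R$. Use the section $e=(1,s)$ to write $W^+_R=\cO e\oplus W_R$. Over $Q$ we then have $g=\phi\circ u$ for a map $u\colon A\otimes W^+\to A$ with $u(-\otimes e)=\mathrm{id}$. Thus $g_b=(\phi\otimes1)\circ u_b$, where
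\[
u_b\colon A\otimes\rD^bW^+\to A\otimes\rD^{b-1}W^+
\]
is defined like $g_b$. Decompose $\rD^bW^+=\bigoplus_{j\leq b}e^{[b-j]}\rD^jW$. On the summands with $j<b$, the map $u_b$ is triangular with identity maps on the diagonal, so it is an isomorphism. Hence $u_b$ is a split surjection with kernel isomorphic to $A\otimes\rD^bW$. The formula follows.
\end{proof}

If $w=\rk W$, then the ranks of $\rD^bW$, $\rD^{b-1}W^+$ and $\rD^bW^+$ are in the proportion $w:b:b+w$.

\begin{proposition}\label{almost}
Let $V\neq0$ be global and let $H\in\mathbf C(V)$. Then $H^n\oplus V$ is global for every $n\geq1$.
\end{proposition}

\begin{proof}
First let $0\to H\to A\to B\to0$ be any exact sequence in $\mathbf E$ with $A$ and $B$ global. Tensor it with a multiple of $\rho$ and apply Lemma \ref{kernel}(2) with $b=nw$. By \eqref{coeff}, the bundle $H^n\oplus A$ is global for every $n\geq1$.

Now induct on the length of a coresolution of $H$, the case $H=0$ being trivial. There is an exact sequence $0\to H\to V^a\to H'\to0$ with $H'\oplus V$ global. Apply the previous paragraph to
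\[
0\to H\to V^{a+1}\to H'\oplus V\to0.
\]
It shows that $H^{n(a+1)}\oplus V^{a+1}$ is global, and therefore so is $H^n\oplus V$.
\end{proof}

The first part of Lemma \ref{kernel} lets us correct the class of a bundle in $K$-theory.

\begin{proposition}\label{Kclass}
Suppose that $\sX_U$ has a nonzero regular bundle. Then there is a global $V$ with $[V]=n[\chi_Q]$ in $K_0(\mathbf E)$ for some $n>0$.
\end{proposition}

\begin{proof}
The tensor product makes $K_0(\mathbf E)\otimes\bQ$ a commutative algebra, possibly without unit. For $H\neq0$ put $\nu(H)=[H]/\rk H$. By \eqref{absorb}, the element $e=\nu(\chi_Q)$ is idempotent. Let $E$ be the tensor product of $\rho$ with a nonzero regular bundle on $\sX_U$. Put $r=\rk E$ and $v=\nu(E_Q)$.

We claim that $v-e$ is nilpotent. The bundles $E_Q^d$ and $\chi_Q^r$ are isomorphic over the henselization at any $y\in Q$. Since $Q$ is quasi-affine, a nonzero multiple of the value of this isomorphism at $y$ lifts to a map $E_Q^d\to\chi_Q^r$, which is then an isomorphism near $y$. Choose finitely many such maps, say $s$ of them, so that near every point one of them is an isomorphism. The tensor product of their cones is acyclic, so $(v-e)^s=0$.

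It follows that $(v^2-v)^s=0$. Choose $h\in\bQ[t]$ with $h\equiv0$ modulo $t^s$ and $h\equiv1$ modulo $(t-1)^s$. Then $h(v)$ is an idempotent which differs from $h(e)=e$ by a nilpotent element, so $h(v)=e$. Hence $e$ lies in the finite-dimensional affine space
\[
\mathbf A=\Bigl\{\sum_{k\geq1}c_kv^k\ :\ c_k\in\bQ,\ \sum c_k=1\Bigr\}.
\]
Let $\Omega\subset\mathbf A$ consist of the elements of the form $\nu(F_Q)$, with $F$ nonzero and regular on $\sX_U$. Direct sums show that $\Omega$ is closed under rational convex combinations.

We show that $\Omega$ is dense. Any $a\in\mathbf A$ can be written as
\[
a=\frac{[A_Q]-[B_Q]}{\rk A-\rk B},
\]
where $A$ and $B$ are direct sums of positive tensor powers of $E$ and $\rk A>\rk B$. As $\rho$ is a tensor factor of $E$, the bundles $N_b$ of Lemma \ref{kernel}(1) satisfy
\[
\nu((N_b)_Q)=\frac{(b+w)[A_Q]-b[B_Q]}{(b+w)\rk A-b\rk B}.
\]
These elements lie in $\Omega$ and converge to $a$. Thus $e$ lies in a simplex with vertices in $\Omega$, and so $e\in\Omega$. If $e=\nu(F_Q)$, then a suitable multiple of $F_Q$ has the required class.
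\end{proof}

\subsection{Self-Extensions}

In contrast to Proposition \ref{almost}, the next result has no error term.

\begin{proposition}\label{selfext}
Let $0\to A\to G\to A\to0$ be exact in $\mathbf E$. If $A$ is global, then so is $G$.
\end{proposition}

\begin{proof}
After tensoring with a multiple of $\rho$, we may assume that $A=E_Q$ for a regular bundle $E$ on $\sX_U$. Put $\mathcal A=\pi_*\sEnd(E)$. Spread $G$ out to a self-extension of $E$ over $T_U$, for some neighborhood $p\colon T\to X$, and put $P=p_*\cO_T$. By Lemma \ref{reg}(2) its class is an element
\[
\xi\in\rH^1(T_U,\mathcal A)=\rH^1(U,\mathcal A\otimes P).
\]
We will deform $E$ over the exterior algebra of $P$, and then approximate this algebra by one which is locally free of finite rank.

\emph{Step 1: the deformation.} On the small \'etale site of $U$ consider the sheaves of groups
\[
\mathcal G_k=1+\mathcal A\otimes{\textstyle\bigwedge^{\geq k}}P,\qquad\mathcal G=\mathcal G_1.
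\]
They form a finite central filtration with quotients $\mathcal A\otimes\bigwedge^kP$. For $k\geq2$ the affine scheme $T_k$ of Lemma \ref{wedge} lies over $U$, because $p$ is injective over $Z$. So $\rH^2(U,\mathcal A\otimes\bigwedge^kP)=0$ for $k\geq2$, and $\xi$ lifts to $\rH^1(U,\mathcal G)$. Represent a lift by a cocycle $(g_{ij})$ on a finite affine \'etale cover $\{U_i\}$ of $U$.

\emph{Step 2: its form over $T_U$.} The diagonal of $T\times_XT$ gives a decomposition $p^*P=\cO_T\theta\oplus P'$. Here $P'$ is the direct image of the structure sheaf of the complement of the diagonal, which is an affine scheme lying over $T_U$. Applying Lemma \ref{wedge} to this scheme, we obtain
\begin{equation}\label{acyclic}
\rH^1(T_U,\mathcal A\otimes{\textstyle\bigwedge^k}P')=0\qquad\text{for all }k\geq1.
\end{equation}
Setting $P'$ equal to zero retracts $\mathcal G|_{T_U}$ onto its subgroup $1+\mathcal A\theta$. This takes $(g_{ij})$ to a cocycle $(1+\xi_{ij}\theta)$, where $(\xi_{ij})$ represents $\xi$. The $\mathcal G_k$ induce a central filtration on the kernel of the retraction, whose quotients are direct sums of the sheaves in \eqref{acyclic}. So the retraction is injective on $\rH^1$. Consequently there are sections $h_i$ of $\mathcal G$ over $U_i\times_XT$ with
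\begin{equation}\label{cobound}
g_{ij}h_j=h_i(1+\xi_{ij}\theta).
\end{equation}

\emph{Step 3: approximation.} By Lemma \ref{lazard} we can write $P=\colim L_\alpha$ on $\sY$, where the $L_\alpha$ are vector bundles. Then $\bigwedge^\bullet P=\colim\bigwedge^\bullet L_\alpha$ as graded algebras. Pull the finitely many sections $g_{ij}$ and $h_i$ back to $\sX$, and $\theta$ back to $\sY_T$. For large $\alpha$ they are all defined with $L=L_\alpha$ in place of $P$, and they satisfy the cocycle condition and \eqref{cobound}.

Glue the bundles $E\otimes\bigwedge^\bullet L$ on the stacks $\sX_{U_i}$ by left multiplication by $g_{ij}$. The result is a vector bundle $E'$ on $\sX_U$. It is an iterated extension of the bundles $E\otimes\bigwedge^kL$, so it is regular. On $\sY_T$, the composite $L\to P\to\cO\theta$ splits the inclusion of $\cO\theta$ into $L$. Thus $L=\cO\theta\oplus K$ for a vector bundle $K$, and $\bigwedge^\bullet L=(\cO\oplus\cO\theta)\otimes\bigwedge^\bullet K$. By \eqref{cobound},
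\[
E'|_{T_U}\cong G\otimes{\textstyle\bigwedge^\bullet}K.
\]
Now \eqref{coeff} shows that $G$ is global.
\end{proof}

\subsection{Glueing Regular Bundles}

\begin{proposition}\label{chiglobal}
If $\sX_U$ has a nonzero regular bundle, then $\chi_Q$ is global.
\end{proposition}

\begin{proof}
Write $\chi$ for $\chi_Q$, and let $V$ and $n$ be as in Proposition \ref{Kclass}. Proposition \ref{cores} gives $V\in\mathbf C(\chi)$ and $V^\vee\in\mathbf C(\chi^\vee)$. So $V$ has both a finite coresolution and a finite resolution by multiples of $\chi$. Splicing them, we get a bounded exact complex of multiples of $\chi$ which has $V$ among its cycles. Let $\Pi=V\oplus H$ be the direct sum of all the cycles. Then $[H]\in\bZ[\chi]$, and there is an exact sequence
\begin{equation}\label{periodic}
0\to\Pi\to\chi^a\to\Pi\to0
\end{equation}
with $a>0$. Since $[H^n]\in\bZ[V]$, we have $H^n\in\mathbf C(V)$. By Proposition \ref{almost} the bundle $H^n\oplus V$ is global. Adding $V^{n-1}$, we see that $\Pi^n$ is global, and hence so is $\Pi$. Now apply Proposition \ref{selfext} to \eqref{periodic}.
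\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
We may work in Situation \ref{sit}. Let $U\subset X$ be maximal among the open subspaces over which $\sX$ has a regular bundle of positive rank. Suppose that $U\neq X$, and choose $\eta$ as above. By Proposition \ref{chiglobal} and \eqref{absorb}, there is a regular bundle $E$ on $\sX_U$ of rank $md>0$ with $E_Q\cong\chi_Q^m$. This is also true, trivially, if $Q$ is empty.

Spread out the cover defining $\chi$, and this isomorphism, to a neighborhood $p\colon T\to X$. Glueing gives a vector bundle over $U\cup p(T)$. It is regular, because a morphism from a henselian local scheme to $U\cup p(T)$ factors through $U$ or through $T$. This contradicts the maximality of $U$.

So $\sX$ has a regular bundle of some rank $r>0$. By Lemma \ref{reg}(5) its frame bundle $F$ is an algebraic space. \'Etale locally on $X$, the stack $\sX$ has a finite cover $C$ by an affine scheme, and then $F\times_{\sX}C$ is affine. By Chevalley's theorem $F\to X$ is affine. As $\sY\to X$ has finite diagonal, $F\to\sY$ is affine too. This means that $\sX\to\sY\times\mathrm B\GL_r$ is affine, and we conclude by Theorem \ref{TG}.
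\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{C}}]
An $n$-torsion class in $\rH^2(\sX,\mathbf G_m)$ comes from a $\mu_n$-gerbe over $\sX$. This gerbe again satisfies the hypotheses of Theorem \ref{T1}, so it has the resolution property. Hence the class comes from an Azumaya algebra (see \cite[\S1.2]{Mathur}, and \cite[Theorem 3.6]{EHKV} for schemes). This proves (1). For (2), a separated algebraic space of finite type over a field and of dimension at most $2$ has the resolution property by \cite[\S3.1]{Mathur}. Part (3) is a special case of Theorem \ref{T1}(1).
\end{proof}

\section{The Resolution Property Does Not Descend to the Coarse Space}

In this section we work over $\bC$.

\subsection{The Toric Threefold of Jessen's Icosahedron}

Let $G\subset\GL_3(\bZ)$ be the group of order $24$ generated by the sign changes and the cyclic permutations of the coordinates. Consider the $G$-orbits of the two cones
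\[
\langle(2,1,0),(0,2,1),(1,0,2)\rangle,\qquad\langle(2,1,0),(-2,1,0),(0,2,1)\rangle.
\]
Each octant is the union of one cone of the first kind and of halves of three cones of the second kind. These twenty cones define a complete simplicial fan. Its twelve rays form a single $G$-orbit, and their generators are the vertices of Jessen's icosahedron. Let $Y$ be the corresponding toric threefold, and let $L$ be the sum of its twelve boundary divisors. The boundary divisors span $\rH^2(Y,\bQ)$, so
\begin{equation}\label{inv}
\rH^2(Y,\bQ)^G=\bQ L.
\end{equation}

Let $\Gamma=(G\times G)\rtimes\bZ/2$ act on $Y\times Y$, the second factor exchanging the two copies of $Y$. Our example is the proper algebraic space
\[
X=(Y\times Y)/\Gamma=\Sym^2(Y/G).
\]

We study $X$ through a surface. Let $\Sigma$ be the smooth complete toric surface with the twelve rays
\[
(\pm1,0),\quad(\pm2,\pm1),\quad(\pm1,\pm1),\quad(0,\pm1),
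\]
and write $D_u$ for the boundary curve of a ray $u=(u_1,u_2)$. The inclusion $\bZ^2\times0\subset\bZ^3$ maps each cone of $\Sigma$ into a cone of $Y$. Let $\iota\colon\Sigma\to Y$ be the resulting morphism, followed by the translation by a point $t$ of the torus of $Y$. We record three facts.

First, $\iota$ contracts the six curves $D_{(\pm1,\pm1)}$ and $D_{(0,\pm1)}$. Indeed, their rays lie in the interiors of the cones $\langle(2,\pm1,0),(-2,\pm1,0)\rangle$, which span the plane of $\Sigma$.

Second, the piecewise linear function which equals $1$ on the twelve ray generators of $Y$ also equals $1$ on those of $\Sigma$. For example, $(1,0,0)$ is the midpoint of $(1,0,2)$ and $(1,0,-2)$, which span a cone. Hence $\iota^*L=-K_\Sigma$, and $K_\Sigma^2=12-12=0$.

Third, the two coordinate characters define fibrations $\Sigma\to\bP^1$ with fiber classes
\[
f=\tfrac12\sum|u_2|D_u,\qquad f'=\tfrac12\sum|u_1|D_u.
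\]
We have $f\cdot f'=1$. Put $\lambda=-\frac12K_\Sigma$ and $C=D_{(1,0)}$, so that $C^2=-4$. Comparing coefficients and using adjunction, we find
\begin{equation}\label{classes}
\lambda=f'-f+N,\qquad\lambda^2=0,\qquad\lambda\cdot f=\lambda\cdot f'=1,\qquad\lambda\cdot C=-1,
\end{equation}
where $N=\frac12\sum D_{(\pm1,\pm1)}+\sum D_{(0,\pm1)}$ is supported on the contracted curves.

\subsection{An Inequality for the Second Chern Character}

Let $\varphi\colon\Sigma\to\bP^1$ be the fibration with fiber class $f$.

\begin{lemma}\label{fiber}
Let $V$ be a vector bundle on $\Sigma$ with $c_1(V)=0$ which is trivial on the generic fiber of $\varphi$. Then $c_2(V)\geq0$. If equality holds, then $V$ is pulled back from $\bP^1$.
\end{lemma}

\begin{proof}
By Riemann--Roch and the Leray spectral sequence,
\[
c_2(V)=\operatorname{length}(\mathrm R^1\varphi_*V)-\deg\varphi_*V.
\]
The determinant of $\varphi^*\varphi_*V\to V$ is a nonzero section of $\cO(-(\deg\varphi_*V)f)$. So $\deg\varphi_*V\leq0$, and the map is an isomorphism if this degree is zero.
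\end{proof}

\begin{proposition}\label{ineq}
Let $E$ be a vector bundle on $\Sigma$ which is trivial on the components of $N$, and which has the same splitting type on general fibers of the classes $f$ and $f'$. Then $\ch_2(E)\leq0$. If equality holds, then every section of $E$ which vanishes at some point of $\Sigma$ vanishes identically on $C$.
\end{proposition}

\begin{proof}
Let the splitting type be $\bigoplus_{i=1}^k\cO(a_i)^{r_i}$ with $a_1>\dots>a_k$. Extend the Harder--Narasimhan filtration on the generic fiber of $\varphi$ to a filtration $F_1\subset\dots\subset F_k=E$ by saturated subsheaves. The $F_i$ are locally free and the quotients $E_i=F_i/F_{i-1}$ are torsion-free. For a divisor class $B$ put
\[
w(B)=\sum_ia_i\,c_1(E_i)\cdot B=\sum_{i<k}(a_i-a_{i+1})\,c_1(F_i)\cdot B+a_k\,c_1(E)\cdot B.
\]
The restriction of $F_i\to E$ to any integral curve is injective. Applying this to the components of $N$ gives $w(N)\leq0$. Applying it to a general fiber of class $f'$ gives
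\begin{equation}\label{polygon}
c_1(F_i)\cdot f'\leq\sum_{j\leq i}r_ja_j=c_1(F_i)\cdot f,
\end{equation}
with equality for $i=k$. Thus $w(f')\leq w(f)$, and \eqref{classes} shows that $w(\lambda)\leq0$.

Write $c_1(E_i)=r_i(a_i\lambda+\zeta_i)$, so that $\zeta_i\cdot f=0$. By the Hodge index theorem $\zeta_i^2\leq0$, with equality only if $\zeta_i\in\bQ f$. The discriminant
\[
\Delta_i=2r_ic_2(E_i)-(r_i-1)c_1(E_i)^2
\]
equals $c_2(\sEnd(E_i^{\vee\vee}))+2r_i\operatorname{length}(E_i^{\vee\vee}/E_i)$, and it is nonnegative by Lemma \ref{fiber}. Since $\lambda^2=0$, we obtain
\[
\ch_2(E)=\sum_i\frac{c_1(E_i)^2-\Delta_i}{2r_i}=w(\lambda)+\sum_i\frac{r_i\zeta_i^2}{2}-\sum_i\frac{\Delta_i}{2r_i}\leq0.
\]

Suppose that equality holds. Then \eqref{polygon} is an equality for all $i$, so $\zeta_i\cdot f'=0$. As $\zeta_i\in\bQ f$, this gives $\zeta_i=0$. Equality in \eqref{polygon} also shows that the $F_i$ restrict to the Harder--Narasimhan filtration on a general fiber of class $f'$, which is a section of $\varphi$. Next, $\Delta_i=0$ implies that $E_i$ is locally free and that $\sEnd(E_i)$ is pulled back from $\bP^1$. Being trivial on a section of $\varphi$, the bundle $\sEnd(E_i)$ is trivial. By \eqref{classes} we conclude that
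\[
E_i|_C\cong\cO(-a_i)^{r_i}.
\]
If $a_i=0$, then $c_1(E_i)=c_2(E_i)=0$, and the same argument shows that $E_i$ itself is trivial.

Now let $s\neq0$ be a section of $E$, and let $i$ be minimal such that $s$ is a section of $F_i$. Its image in $E_i$ is nonzero, so $a_i\geq0$. If $a_i=0$, this image vanishes nowhere, and neither does $s$. If $a_i>0$, then $F_i|_C$ is an iterated extension of line bundles of negative degree, so $s|_C=0$.
\end{proof}

\subsection{Vector Bundles on a Symmetric Square}

\begin{lemma}\label{atiyah}
Let $F$ be a vector bundle on $\Sigma\times\Sigma$ which is pulled back from $\Sym^2\Sigma$. Suppose that
\[
\ch_2(F)=\beta\boxtimes1+c\,(K_\Sigma\boxtimes K_\Sigma)+1\boxtimes\beta
\]
with $\beta\in\rH^4(\Sigma,\bQ)$ and $c\in\bQ$. Then $\beta=0$.
\end{lemma}

\begin{proof}
Identify the diagonal with $\Sigma$, and consider the map
\[
\delta\colon\Omega^1_{\Sigma\times\Sigma}|_\Sigma=\Omega^1_\Sigma\oplus\Omega^1_\Sigma\to\Omega^1_\Sigma,\qquad(\omega_1,\omega_2)\mapsto\omega_1-\omega_2.
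\]
The Atiyah class of $F$ is invariant under the involution exchanging the factors. This involution acts trivially on $F|_\Sigma$ and changes the sign of $\delta$. So $\delta$ kills the restriction of the Atiyah class. Up to a constant, $\ch_2(F)\in\rH^2(\Sigma\times\Sigma,\Omega^2)$ is the trace of the square of the Atiyah class. Its image in $\rH^2(\Sigma,\Omega^2_\Sigma)$ under $\bigwedge^2\delta$ therefore vanishes. This image is $2\beta-cK_\Sigma^2=2\beta$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
By Cox's construction \cite{Cox}, $Y$ is the coarse space of a smooth proper Deligne--Mumford stack $[W/D]$, where $W\subset\mathbf A^{12}$ is open and $D$ is diagonalizable. The group $G$ permutes the coordinates, preserving $W$ and normalizing $D$. So
\[
\sX=[(W\times W)/((D\times D)\rtimes\Gamma)]
\]
is a smooth proper Deligne--Mumford stack with coarse space $X$. It is the quotient of a quasi-affine scheme by a reductive group, so it has the resolution property by Theorem \ref{TG}.

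Let $V$ be any vector bundle on $X$. Fix $y_0\in Y$ and let $V_0$ be the pullback of $V$ to $Y\times\{y_0\}$, which is a $G$-invariant bundle on $Y$. Each of the three coordinate one-parameter subgroups of the torus gives a family of maps $\bP^1\to Y$, by taking the closures of its orbits. These families are parametrized by the torus and permuted cyclically by $G$. So $V_0$ has the same generic splitting type on all three. The general fibers of classes $f$ and $f'$ map under $\iota$ to members of the first two families. Hence, for general $t$, the bundle $E=\iota^*V_0$ satisfies the hypotheses of Proposition \ref{ineq}.

The class $\ch_2(V)\in\rH^4(Y\times Y,\bQ)$ is $\Gamma$-invariant, and $Y$ has no rational cohomology in odd degrees. By \eqref{inv} and the K\"unneth formula,
\[
\ch_2(V)=\ch_2(V_0)\boxtimes1+c\,(L\boxtimes L)+1\boxtimes\ch_2(V_0)
\]
for some $c\in\bQ$. Pulling back along $\iota\times\iota$ and applying Lemma \ref{atiyah}, we obtain $\ch_2(E)=0$. Thus every section of $E$ with a zero vanishes on $C$.

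The curve $\iota(C)$ is the toric curve $C_0\subset Y$ of the cone $\langle(1,0,2),(1,0,-2)\rangle$, whatever the value of $t$. Let $x\in X$ be the image of a point of $C_0\times\{y_0\}$. Suppose that $V^\vee$ surjects onto the ideal sheaf of $x$. Then $V$ has a section which vanishes only at $x$. Since $Y\times\{y_0\}\to X$ is finite, the induced section of $E$ vanishes at a point of $C$ but not on all of $C$. This contradiction proves (1).

For (2), Hausen \cite[Theorem 3 and the discussion following it]{Hausen} shows that every $\bQ$-factorial toric variety embeds into a smooth toric variety. Completing this variety and resolving the boundary, we get a closed embedding of $Y$ into a smooth complete toric variety $M$. The map
\[
(y_1,y_2)\longmapsto\sum_{g\in G}\bigl([gy_1]+[gy_2]\bigr)
\]
induces a finite morphism $X\to\Sym^{48}M$. Adding a fixed zero-cycle gives finite morphisms $X\to\Sym^nM$ for all $n\geq48$. By Theorem \ref{TG} and (1), the target does not have the resolution property.
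\end{proof}

\begin{remark}
The stack $\sX$ just constructed satisfies the second hypothesis of Theorem \ref{T1}, with $\sY=\sX$, but not the first. So the second hypothesis is strictly weaker. We do not know whether Theorem \ref{T1}(2) holds when $\sY$ is wild or has stabilizers of positive dimension. Nor do we know whether the resolution property descends to coarse spaces in characteristic $p$, where the Atiyah class only detects $\ch_2$ modulo $p$.
\end{remark}

\end{document}
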